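\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\cG}{\mathcal G}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{A Tight Bound for Testing $k$-Colorability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to an absolute constant factor, how many vertices must be sampled to test $k$-colorability in the dense graph model. For all $k\ge2$ and $0<\eps\le1/(4k)$ the answer is $\Theta(\log^2k/\eps)$. This improves the upper bound $O(k\log k/\eps)$ of Xu and the lower bound $\Omega(\log k/\eps)$ of Kushnir and Shapira, and it disproves their conjecture that the latter is tight. We also give a tight bound in the remaining nonvacuous range $1/(4k)<\eps<1/(2k)$. The upper bound rests on an entropy argument and extends to all constraint satisfaction problems of fixed arity. The lower bound comes from random subgraphs of symplectic graphs.
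\end{abstract}

\section{Introduction}

A graph can fail to be $k$-colorable even though all of its small subgraphs are $k$-colorable. This cannot happen when the failure is robust. Call an $n$-vertex graph \emph{$\eps$-far} if it stays non-$k$-colorable after the removal of any set of fewer than $\eps n^2$ edges. The \emph{sample complexity} $S_k(\eps)$ is the least $q$ such that, in every $\eps$-far graph, $q$ random vertices induce a non-$k$-colorable subgraph with probability at least $2/3$. A random coloring shows that no graph is $\eps$-far when $\eps\ge1/(2k)$. For smaller $\eps$, all large complete graphs are $\eps$-far.

The study of this quantity goes back to Bollob\'as, Erd\H os, Simonovits and Szemer\'edi~\cite{BESS} and to R\"odl and Duke~\cite{RD}, whose arguments use the regularity lemma. Goldreich, Goldwasser and Ron~\cite{GGR} gave the first polynomial bound, $\tilde O(k^2/\eps^3)$. Alon and Krivelevich~\cite{AK} proved an upper bound of $\tilde O(k/\eps^2)$ and a lower bound of $\Omega(1/\eps)$, and Sohler~\cite{Sohler} proved an upper bound of $\tilde O(k^6/\eps)$.

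The latest upper bounds all use containers. Blais and Seth~\cite{BS1} obtained $O(\frac k\eps\log^2\frac1\eps)$, Kushnir and Shapira~\cite{KS} obtained $O(\frac k\eps\log\frac1\eps)$, and Xu~\cite{Xu} obtained $O(\frac k\eps\log k)$, which settles the dependence on $\eps$ for fixed $k$. Kushnir and Shapira also proved that $S_k(\eps)=\Omega(\log k/\eps)$ and conjectured that this is the correct order. An exponential gap in the dependence on $k$ thus remained. We close it.

\begin{theorem}\label{thm:main}
Let $k\ge2$ and $0<\eps<1/(2k)$, and put
\[
 \eta:=1-2k\eps,\qquad \Lambda:=1+\frac{\log k}{\log(2/\eta)}.
\]
Then $S_k(\eps)=\Theta(\Lambda^2/\eps)$, with absolute implied constants. In particular,
\[
 S_k(\eps)=\Theta\!\left(\frac{\log^2k}{\eps}\right)\qquad\text{whenever }\eps\le\frac1{4k}.
\]
\end{theorem}

So the conjecture of Kushnir and Shapira is false, though only by a factor of $\log k$. The parameter $\Lambda$ has order $\log k$ unless $\eta$ is close to $0$, in which case every $\eps$-far graph is almost complete.

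The bound $O(\log^2k/\eps)$ holds for arbitrary constraints. The terms used below are defined in Section~\ref{sec:notation}.

\begin{theorem}\label{thm:csp}
Let $k,\ell\ge2$ and $0<\eps\le1$. Suppose that every $k$-coloring of an $n$-vertex constraint system of arity $\ell$ violates at least $\eps\binom n\ell$ constraints. Then the system induced on $O(\ell^7\log^2k/\eps)$ random vertices is unsatisfiable with probability at least $2/3$.
\end{theorem}

The best earlier bounds for this problem were $\tilde O(k\ell^3/\eps)$, by Blais and Seth~\cite{BS2}, and $\tilde O(\ell^{12}\log^2k/\eps^7)$, by Bernasconi, Castiglioni, Celli, Farina and Malavolta~\cite{BCCFM}.

For the upper bound we enlarge the sample one vertex at a time, as in the greedy algorithm of Mathieu and Schudy~\cite{MS}. We show that a new vertex is on average hardly more expensive to color than an old one. By the usual symmetrization argument, this reduces to bounding an offset Rademacher average, a notion due to Liang, Rakhlin and Sridharan~\cite{LRS}. We estimate costs by sampling, as in the margin bounds of~\cite{SFBL}, and use entropy as a potential, as Manurangsi and Raghavendra~\cite{MR} did for rounding dense constraint problems. The main point is to sum over all scales without losing a factor of $\log(1/\eps)$. The telescoping argument that achieves this is in the spirit of van Handel's interpolation method~\cite{vH}.

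For the lower bound we use symplectic graphs~\cite{TW}, whose random subgraphs also appear in the Ramsey constructions of Conlon and Ferber~\cite{CF}. These graphs have $\exp(\Omega(\log^2k))$ large independent sets, and this is enough freedom to color $\Omega(k\log^2k)$ random vertices. The proof combines a second moment estimate with concentration, an idea that goes back to Frieze~\cite{Frieze}.

\section{Notation and conventions}\label{sec:notation}

Logarithms are natural, $[k]=\{1,\dots,k\}$, $y_+=\max\{y,0\}$, and all implied constants are absolute. A \emph{coloring} is any map into $[k]$. If the sample size exceeds $n$, the whole vertex set is sampled.

A \emph{constraint system of arity $\ell$} on a vertex set $V$ specifies, for each $\ell$-subset of $V$, a set of forbidden colorings. It is \emph{satisfiable} if some coloring of $V$ violates none of these constraints. A list of $\ell$ colored vertices is \emph{forbidden} if the vertices are distinct and their coloring is forbidden. Given a sequence $x_1,\dots,x_m\in V$ and a coloring of the positions $[m]$, an $\ell$-set of positions is \emph{violated} if it carries a forbidden list. A graph is the system of arity $2$ that forbids monochromatic edges.

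For $q\le n$, a sequence of $q$ independent uniform vertices can be coupled to lie inside a uniform $q$-subset. It therefore suffices to prove upper bounds for independent samples.

We write $H$, $I$ and $\KL$ for entropy, mutual information and relative entropy. We use the inequalities of Pinsker, Bernstein, Chernoff and Hoeffding in their standard forms~\cite{BLM}. We also use the \emph{bounded difference inequalities}~\cite{BLM}: if a function of $m$ independent variables changes by at most $1$ when one variable changes, then its variance is at most $m$, and it exceeds its mean by $u$ with probability at most $e^{-2u^2/m}$.

\section{Distance characterization}

\begin{lemma}\label{lem:blowup}
Suppose that each $v\in V$ occurs exactly $n_v\ge1$ times in a sequence. The least possible number of violated sets of positions is
\[
 \min_{\varphi:V\to[k]}\ \sum_{e\text{ violated by }\varphi}\ \prod_{v\in e}n_v .
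\]
\end{lemma}

\begin{proof}
Coloring each position according to its vertex attains this value. Conversely, given a coloring of the positions, let $\varphi(v)$ be the color of a random occurrence of $v$, chosen independently for each $v$. The expectation of the displayed sum is the number of violated sets of positions.
\end{proof}

For a graph, the lemma computes the distance of the \emph{blow-up} in which each $v$ is replaced by $n_v$ nonadjacent twins. A \emph{weighted graph} is a graph with a probability measure $w$ on its vertices. The \emph{cost} of a coloring is the sum of $w(u)w(v)$ over its monochromatic edges $uv$.

\begin{lemma}\label{lem:weighted}
Suppose that every coloring of a weighted graph costs more than $\eps$, and that $q$ independent samples from $w$ induce a $k$-colorable graph with probability more than $1/3$. Then $S_k(\eps)>q$.
\end{lemma}

\begin{proof}
Take $n$-vertex blow-ups with $n_v/n\to w(v)$. By Lemma~\ref{lem:blowup}, they are eventually $\eps$-far. The projections of $q$ distinct random vertices converge in distribution to $q$ independent samples from $w$, and these projections determine colorability.
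\end{proof}

\section{A generalization lemma}

In our application, $\sigma$ below describes a colored sample, $W_{a,c}$ is the set of obstacles to giving vertex $a$ color $c$, and $f_a(\sigma)$ is the cost of the best color for $a$. The lemma says that these costs cannot correlate much with random signs. To prove it, we reveal at each scale exactly the information about the signs that substantially helps to predict a sample from $\sigma$. Little is revealed in total, and what stays hidden has little effect on the costs at that scale.

\begin{lemma}\label{lem:general}
Let $\nu$ be a probability measure on a finite set $\Omega$, let $h\ge1$ and $k\ge2$, and let $W_{a,c}\subseteq\Omega$ for $a\in[N]$ and $c\in[k]$. For a probability measure $\sigma$ on $\Omega$, put $f_a(\sigma):=\min_c\sigma(W_{a,c})$. If $\xi$ is uniform in $\{\pm1\}^N$ and $0<\gamma\le1/2$, then
\[
 \E\Bigl[\max_{\sigma:\,\KL(\sigma\|\nu)\le h}\ \sum_{a=1}^N(\xi_a-\gamma)f_a(\sigma)\Bigr]_+=O(\gamma^{-5}h\log k).
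\]
\end{lemma}

\begin{proof}
Add to $\Omega$ a point lying in no $W_{a,c}$, give it mass $1/2$, halve the other masses, and replace $h$ by $2h$. All previously admissible measures remain admissible, and so is the point mass at the new point, for which every $f_a$ vanishes. We may thus omit the positive part.

Fix a maximizer $\sigma_\xi$ for each $\xi$, and write $f_a:=f_a(\sigma_\xi)$. Given $\xi$, let $X_1,X_2,\dots$ be independent samples from $\sigma_\xi$, and put $X^t:=(X_1,\dots,X_t)$. Set
\[
 \delta:=2^{-15}\gamma,\qquad K:=\lceil16\delta^{-2}\log(2k)\rceil,\qquad s_j:=2^{-j},\qquad t_j:=2^jK\quad(j\ge0).
\]

\medskip\noindent\textbf{Choosing a partition at each scale.}
We identify a partition $\cG$ of $\{\pm1\}^N$ with the random cell containing $\xi$. Define
\[
 \Psi(t):=\frac1t\min_{\cG}\bigl\{I(\xi;X^t\mid\cG)+\delta^2H(\cG)\bigr\},
\]
and let $\cG_j$ be a minimizer for $t=t_j$. The trivial partition gives
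\[
 0\le\Psi(t)\le I(\xi;X^t)/t\le\E\KL(\sigma_\xi\|\nu)\le h.
\]
Since $I(\xi;X^t\mid\cG)=H(X^t\mid\cG)-tH(X_1\mid\xi)$, subadditivity of entropy gives $I(\xi;X^{2t}\mid\cG)\le2I(\xi;X^t\mid\cG)$. Using $\cG_j$ as a candidate for $t_{j+1}$, we get $\Psi(t_{j+1})\le\Psi(t_j)-\delta^2H(\cG_j)/(2t_j)$. Telescoping yields
\begin{equation}\label{eq:budget}
 \sum_{j\ge0}s_jH(\cG_j)\le\frac{2Kh}{\delta^2}.
\end{equation}
Let $C$ be a cell of $\cG_j$ and let $B\subseteq C$. Splitting $C$ into $B$ and $C\setminus B$ increases $H(\cG_j)$ by $\Pr[C]\,H(\mathbf 1_B\mid C)$ and decreases $I(\xi;X^{t_j}\mid\cG_j)$ by $\Pr[C]\,I(\mathbf 1_B;X^{t_j}\mid C)$. By minimality,
\begin{equation}\label{eq:stable}
 I(\mathbf 1_B;X^{t_j}\mid C)\le\delta^2H(\mathbf 1_B\mid C).
\end{equation}

\medskip\noindent\textbf{Estimating a cost from the sample.}
Fix $a$ and $j$, and abbreviate $f=f_a$, $s=s_j$, $t=t_j$. Let $\hat p_c$ be the fraction of $X_1,\dots,X_t$ lying in $W_{a,c}$, let $p_c:=\sigma_\xi(W_{a,c})$, and let $\hat f:=\min_c\hat p_c$. Condition on $\xi$. For $0<u\le1$,
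\[
 \Pr\bigl[\,|\min\{\hat p_c,s\}-\min\{p_c,s\}|\ge us\,\bigr]\le2e^{-Ku^2/3}.
\]
For $p_c\le s$ this is Bernstein's inequality, since $ts=K$. For $p_c>s$ it follows by stochastic domination from the case $p_c=s$. Taking a union bound over $c$ and integrating over $u$, we obtain
\begin{equation}\label{eq:estimate}
 \E\bigl[\,|\min\{\hat f,s\}-\min\{f,s\}|\bigm|\xi\,\bigr]\le4s\sqrt{\log(2k)/K}\le\delta s.
\end{equation}
Also $\E[\hat f\mid\xi]\le f$.

\medskip\noindent\textbf{Bounding the covariance in a cell.}
Put $g_j(y):=(\min\{y,s_j\}-s_j/2)_+$. Then $0\le g_j\le s_j/2$, and $\sum_jg_j(y)=y$ for $y\in[0,1]$. In this step, all probabilities are conditional on a fixed cell $C$ of $\cG_j$. Let $\pi:=\Pr[\hat f\ge s/4]$. We claim that
\begin{equation}\label{eq:cov}
 \Cov(\xi_a,g_j(f))\le768\,\delta s\pi^2\le768\,\delta s\,\E\min\{1,4f/s\}^2 .
\end{equation}
The second inequality follows from the inequalities of Markov and Jensen. For the first there are two cases.

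Suppose that $\pi\ge1/16$. By \eqref{eq:stable}, $I(\xi_a;X^t)\le\delta^2$. By Pinsker's inequality, the law of $(\xi_a,X^t)$ is then within total variation distance $\delta$ of the product of its marginals, so $\Cov(\xi_a,g_j(\hat f))\le\delta s$. By \eqref{eq:estimate}, replacing $\hat f$ by $f$ changes the covariance by at most $2\delta s$. Finally, $3\delta s\le768\,\delta s\pi^2$.

Suppose that $\pi<1/16$. Let $B:=\{f>s/2\}$ and $\beta:=\Pr[B]$. As $g_j(f)$ vanishes outside $B$, the covariance is at most $s\beta$, and we may assume that $\beta>0$. By \eqref{eq:estimate} and Markov's inequality, $\Pr[\hat f\ge s/4\mid B]\ge1-4\delta\ge3/4$. Data processing gives
\[
 I(\mathbf 1_B;X^t)\ge\beta\KL(P_{X^t|B}\,\|\,P_{X^t})\ge\beta\Bigl(\frac34\log\frac1\pi-\log2\Bigr)\ge\frac\beta2\log\frac1\pi .
\]
By \eqref{eq:stable}, the left side is at most $\delta^2\beta\log(e/\beta)$. Hence $\beta\le e\pi^{1/(2\delta^2)}\le\delta\pi^2$, which proves \eqref{eq:cov}.

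\medskip\noindent\textbf{Summing over the scales.}
Splitting the sum at $s_j=4f$ shows that $\sum_js_j\min\{1,4f/s_j\}^2\le16f$. Thus \eqref{eq:cov} gives
\begin{equation}\label{eq:covsum}
 \sum_j\E\Cov(\xi_a,g_j(f_a)\mid\cG_j)\le16\cdot768\,\delta\,\E f_a\le\frac\gamma2\,\E f_a .
\end{equation}
Let $\mu_{a,j}:=\E[\xi_a\mid\cG_j]$. Pinsker's inequality and the independence of the signs give
\[
 \sum_a\E\mu_{a,j}^2\le2\sum_aI(\xi_a;\cG_j)\le2H(\cG_j).
\]
Since $\mu\le\gamma/2+\mu^2/(2\gamma)$ for all real $\mu$, it follows that
\begin{equation}\label{eq:means}
 \sum_a\E[\mu_{a,j}\,g_j(f_a)]\le\frac\gamma2\sum_a\E g_j(f_a)+\frac{s_jH(\cG_j)}{2\gamma}.
\end{equation}
Now $\E[\xi_ag_j(f_a)]=\E[\mu_{a,j}g_j(f_a)]+\E\Cov(\xi_a,g_j(f_a)\mid\cG_j)$. Summing over $a$ and $j$ and using \eqref{eq:budget}, \eqref{eq:covsum} and \eqref{eq:means}, we conclude that
\[
 \E\sum_a(\xi_a-\gamma)f_a\le\frac{Kh}{\gamma\delta^2}=O(\gamma^{-5}h\log k).\qedhere
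\]
\end{proof}

\section{The incremental coloring process}

Fix a constraint system of arity $\ell$, and let $x_1,x_2,\dots$ be independent uniform vertices. For $m\ge2\ell$, let $\varphi_m$ be a coloring of $[m]$ with the fewest violated $\ell$-sets, chosen as a function of $x_1,\dots,x_m$. Let $u_m$ be the fraction of the $\ell$-subsets of $[m]$ that it violates.

For a vertex $v$ and a color $c$, consider the fraction of the $(\ell-1)$-sets $J\subseteq[m]$ for which $(v,c)$ and $(x_i,\varphi_m(i))_{i\in J}$ together form a forbidden list. Let $d_m(v)$ be the minimum of this fraction over $c$. Extending $\varphi_m$ by the best color for $x_{m+1}$ shows that
\begin{equation}\label{eq:step}
 u_{m+1}\le\Bigl(1-\frac\ell{m+1}\Bigr)u_m+\frac\ell{m+1}\,d_m(x_{m+1}).
\end{equation}
For an old vertex $x_i$ we may take $c=\varphi_m(i)$, and then sets $J$ containing $i$ contribute nothing. Therefore
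\begin{equation}\label{eq:old}
 \frac1m\sum_{i=1}^md_m(x_i)\le\frac{\ell\binom m\ell u_m}{m\binom m{\ell-1}}\le u_m .
\end{equation}

\begin{lemma}\label{lem:new}
For $m\ge2\ell$ and $0<\gamma\le1/2$, there is a function $Z_m\ge0$ of $x_1,\dots,x_m$ such that
\[
 \E[d_m(x_{m+1})\mid x_1,\dots,x_m]\le(1+4\gamma)u_m+2Z_m,
 \qquad
 \E Z_m=O\!\left(\frac{\ell\log^2k}{\gamma^5m}\right).
\]
\end{lemma}

\begin{proof}
Let $\bar d$ be the average of $d_m$ over $V$, and put
\[
 Z_m:=\Bigl[(1-\gamma)\bar d-\frac{1+\gamma}m\sum_{i=1}^md_m(x_i)\Bigr]_+ .
\]
The first assertion follows from \eqref{eq:old}. For the second, take $2m$ independent uniform vertices $y_{i,+},y_{i,-}$ and independent uniform signs $\xi_i$, and realize the sample as $x_i=y_{i,-\xi_i}$. The vertices $y_{i,\xi_i}$ form an independent copy of the sample. By Jensen's inequality,
\begin{align*}
 m\,\E Z_m&\le\E\Bigl[\sum_i\bigl((1-\gamma)d_m(y_{i,\xi_i})-(1+\gamma)d_m(y_{i,-\xi_i})\bigr)\Bigr]_+\\
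 &\le\E\Bigl[\sum_i(\xi_i-\gamma)d_m(y_{i,+})\Bigr]_++\E\Bigl[\sum_i(-\xi_i-\gamma)d_m(y_{i,-})\Bigr]_+ .
\end{align*}
Condition on all the $y$'s. Let $\Omega$ consist of the colored $(\ell-1)$-subsets of $[m]\times\{\pm\}$, with $\nu$ uniform. Let $W_{i,c}$ consist of those whose colored vertices form a forbidden list together with $(y_{i,+},c)$. These objects do not depend on $\xi$.

The colored sample determines $\binom m{\ell-1}$ elements of $\Omega$. If $\sigma$ is uniform on them, then $d_m(y_{i,+})=\min_c\sigma(W_{i,c})$ and, since $m\ge2\ell$,
\[
 \KL(\sigma\|\nu)=\log\frac{\binom{2m}{\ell-1}k^{\ell-1}}{\binom m{\ell-1}}\le\ell\log(3k).
\]
Lemma~\ref{lem:general} bounds the first expectation by $O(\gamma^{-5}\ell\log^2k)$. The second is symmetric.
\end{proof}

\section{Sampling upper bound}

\subsection{The general bound}

\begin{proof}[Proof of Theorem~\ref{thm:csp}]
Let $q\ge\ell^2$. We may assume that $n\ge q$. Let $\mathcal E$ be the event $u_q=0$, which holds whenever the system induced on $\{x_1,\dots,x_q\}$ is satisfiable. For $m\ge q$, put $v_m:=\E[u_m\mathbf 1_{\mathcal E}]$, so that $v_q=0$.

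Apply Lemma~\ref{lem:new} with $\gamma=\ell^{-1}(q/m)^{1/10}$. As $\mathcal E$ is determined by $x_1,\dots,x_m$, inequality \eqref{eq:step} gives
\[
 v_{m+1}\le\Bigl(1+\frac{4q^{1/10}}{m^{11/10}}\Bigr)v_m+O\!\left(\frac{\ell^7\log^2k}{q^{1/2}m^{3/2}}\right).
\]
We have $\sum_{m\ge q}q^{1/10}m^{-11/10}\le11$ and $\sum_{m\ge q}m^{-3/2}\le3q^{-1/2}$. Hence $v_m=O(\ell^7\log^2k/q)$ uniformly in $m$.

Almost surely, each vertex occurs $(1+o(1))m/n$ times among $x_1,\dots,x_m$. By Lemma~\ref{lem:blowup} and $n\ge\ell^2$,
\[
 \liminf_{m\to\infty}u_m\ge\eps\binom n\ell\frac{\ell!}{n^\ell}\ge\frac\eps2 .
\]
Fatou's lemma now gives $\Pr[\mathcal E]=O(\ell^7\log^2k/(\eps q))$. This is at most $1/3$ once $q$ is a large enough multiple of $\ell^7\log^2k/\eps$.
\end{proof}

Taking $\ell=2$ gives $S_k(\eps)=O(\log^2k/\eps)$. This is the upper bound of Theorem~\ref{thm:main} when $\eta>500^{-3}$.

\subsection{Almost complete graphs}

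For smaller $\eta$, the container algorithm of Kleitman and Winston~\cite{KW} suffices.

\begin{proposition}\label{prop:dense}
If $\eta\le500^{-3}$, then $S_k(\eps)=O(k\Lambda^2)=O(\Lambda^2/\eps)$.
\end{proposition}

\begin{proof}
Put $b:=\lfloor\eta^{-1/3}\rfloor\ge500$ and $t:=\lceil\log(kb)/\log b\rceil=O(\Lambda)$. Let $G$ be $\eps$-far. Passing to a balanced blow-up changes neither this property nor the behavior of independent samples, so we may assume that $s:=n/(kb)$ is an integer and $s\ge2$.

Call a vertex set $T$ \emph{sparse} if at least $|T|^2/b$ ordered pairs in $T^2$, including the diagonal, are nonadjacent. Take a maximal family of disjoint sparse $s$-sets. If it had at least $kb/2$ members, we could extend it to a partition into $kb$ sets of size $s$ and give each color to $b$ of them. The number of monochromatic edges would be at most
\[
 \frac12\Bigl(\frac{n^2}k-\frac{kb}2\cdot\frac{s^2}b\Bigr)=\frac{n^2}{2k}\Bigl(1-\frac1{2b^2}\Bigr)<\eps n^2,
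\]
which is impossible. So the set $U$ of uncovered vertices has size more than $n/2$ and has no sparse $s$-subset. By averaging, it has no larger sparse subset either.

Given an independent set $A\subseteq U$, start with $T=U$ and repeat the following while $|T|\ge s$. Take the first $v\in T$, in a fixed order, with fewer than $|T|/b$ non-neighbors in $T$, counting $v$ itself. If $v\notin A$, delete it. Otherwise mark $v$ and replace $T$ by the set of these non-neighbors. At most $t$ vertices are marked, and the final set $C(A)$ contains $A$ and has size less than $s$. Moreover, $C(A')=C(A)$ for every $A'\subseteq A$ containing the marked vertices.

Sample $q:=64kt^2$ independent vertices. With probability at least $1-e^{-q/8}$, at least $q/4$ of them lie in $U$. If in addition the sample is $k$-colorable, then some $16t^2$ positions carry an independent subset of $U$. Hence there are $t$ positions carrying an independent set $A'\subseteq U$, and $8t^2$ other positions whose vertices lie in $C(A')$. The probability of this is at most
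\[
 q^t\binom q{8t^2}(kb)^{-8t^2}\le q^t(8e/b)^{8t^2}\le b^{2t^2}b^{-4t^2},
\]
because $q\le b^{2t}$ and $8e\le\sqrt b$. The two error probabilities sum to less than $1/3$.
\end{proof}

\section{A covering lemma}

Let $p$ be a prime and let $Q:=p^r$. Define a graph $Y=Y(p,r)$ on the pairs $(x,v)\in\F_p^r\times\F_p^r$ with $x\ne0$, by joining $(x,v)$ to $(x',v')$ when $x\cdot v'\ne x'\cdot v$. We give its $Q(Q-1)$ vertices equal weights.

\begin{lemma}\label{lem:far}
If $Q>pk$, then every $k$-coloring of $Y$ costs at least $(1-1/p)^2/(2k)$.
\end{lemma}

\begin{proof}
For a nontrivial additive character $\chi$ of $\F_p$, the matrix $\chi(x\cdot v'-x'\cdot v)$ indexed by $\F_p^{2r}$ has orthogonal rows of length $Q$, and hence operator norm $Q$. Averaging over all characters shows that a vertex set $T$ contains at most $|T|^2/p+(1-1/p)Q|T|$ ordered nonadjacent pairs. So $T$ spans at least $\frac12(1-1/p)(|T|^2-Q|T|)$ edges. Summing over the color classes and using convexity, we find that the cost is at least $\frac12(1-\frac1p)(\frac1k-\frac1{Q-1})$. Finally, $Q-1\ge pk$.
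\end{proof}

For each symmetric $r\times r$ matrix $M$, the set $\Gamma_M:=\{(x,Mx):x\ne0\}$ is independent in $Y$. Let $M$ be uniform among symmetric matrices. A fixed $d$-dimensional subspace lies in $\ker M$ with probability $p^{-d(r-d)-d(d+1)/2}$, and there are at most $4p^{d(r-d)}$ such subspaces. Hence
\begin{equation}\label{eq:rank}
 \Pr[\dim\ker M=d]\le4p^{-d(d+1)/2}.
\end{equation}
Also, for $x\ne0$ the linear map $M\mapsto Mx$ is onto, so each vertex lies in $\Gamma_M$ with probability $1/Q$.

Let $\tau$ be the least number of sets $\Gamma_M$ needed to cover a given sequence of vertices. Let $T(m)\le m$ be its expectation for $m$ independent uniform vertices. Changing one vertex changes $\tau$ by at most $1$. Below, $r_0$ is a sufficiently large absolute constant.

\begin{lemma}\label{lem:plant}
Let $r\ge r_0$, $m\ge p^{r-2}/4$ and $1\le\lambda\le r^2$, where $m$ and $\lambda$ are integers. If $(1+\lambda Q/m)^\lambda\le p^{r^2/16}$, then $T(m)\le T(m-\lambda)+2$.
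\end{lemma}

\begin{proof}
Define a planted distribution on sequences $z_1,\dots,z_m$ as follows. Choose a uniform symmetric $M$ and a uniform $\lambda$-set $J\subseteq[m]$. Draw the $z_i$ independently, from $\Gamma_M$ for $i\in J$ and from $V(Y)$ otherwise. The planted expectation of $\tau$ is at most $T(m-\lambda)+1$. The density with respect to the uniform distribution is
\[
 L(z)=\E_{M,J}\prod_{i\in J}Q\,\mathbf 1[z_i\in\Gamma_M].
\]
The two expectations of $\tau$ differ by $|\Cov(L,\tau)|\le\sqrt{m\Var L}$. It remains to show that $m\Var L\le1$.

Let $(M',J')$ be an independent copy of $(M,J)$, and let $d:=\dim\ker(M-M')$. Then
\[
 \E L^2=\E\,\theta^{|J\cap J'|},\qquad\text{where}\quad\theta:=\frac{Q^2|\Gamma_M\cap\Gamma_{M'}|}{|V(Y)|}=\frac{Q(p^d-1)}{Q-1}\le p^d .
\]
Since $\E\theta=1$, intersections of size $0$ or $1$ contribute nothing to $\E L^2-1$. Using $\Pr[|J\cap J'|=i]\le\binom\lambda i(\lambda/m)^i$, we get
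\[
 \Var L\le\E\sum_{i\ge2}\binom\lambda i\Bigl(\frac{\lambda\theta}m\Bigr)^i\le\frac{\lambda^4}{m^2}\,\E\Bigl[p^{2d}\Bigl(1+\frac{\lambda p^d}m\Bigr)^\lambda\Bigr].
\]
If $d\le r/2$, then $\lambda^2p^d/m\le4r^4p^{2-r/2}\le1$, so the last factor is at most $e$. If $d>r/2$, it is at most $p^{r^2/16}\le p^{d^2/4}$ by hypothesis. By \eqref{eq:rank}, the expectation is at most $4e\sum_{d\ge0}p^{3d/2-d^2/4}=O(p^3)$. Thus $m\Var L=O(r^8p^{5-r})$, which is at most $1$ for $r\ge r_0$.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $r\ge r_0$, and let $k$ be an integer with $Q/p^2\le k\le Q/p$. With probability at least $1-k^{-10}$, a sequence of $m_0:=\lfloor2^{-13}r^2k\rfloor$ independent uniform vertices of $Y$ can be covered by $k$ of the sets $\Gamma_M$.
\end{lemma}

\begin{proof}
Let $k/4<m\le m_0$, and define $j$ by $2^{-j}r^2k<m\le2^{1-j}r^2k$. Then $j\ge14$ and $2^j<8r^2$. Put
\[
 \lambda_j:=\Bigl\lfloor\frac{r^2}{16(j+3)}\Bigr\rfloor\ge\frac{r^2}{32(j+3)} .
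\]
Since $1+\lambda_jQ/m\le1+2^jp^2\le p^{j+3}$, Lemma~\ref{lem:plant} gives $T(m)\le T(m-\lambda_j)+2$.

Start from $m_0$ and apply this repeatedly until at most $k/4$ vertices remain. The number of steps with a given $j$ is at most $2^{-j}r^2k/\lambda_j+1\le33(j+3)2^{-j}k$, where we used $k\ge2^{r-2}\ge8r^2$. Therefore
\[
 T(m_0)\le\frac k4+66k\sum_{j\ge14}(j+3)2^{-j}\le\frac k2 .
\]
By bounded differences, $\Pr[\tau>k]\le e^{-k^2/(2m_0)}\le e^{-k/r^2}$. This is at most $k^{-10}$, because $k\ge2^{r-2}$ and $r\ge r_0$.
\end{proof}

\section{Sampling lower bound}

The graph $Y$ handles the largest values of $\eps$, and disjoint copies of it handle $\eps\ge k^{-3}$. For very small $\eps$, some copy would fail to be colorable. There we use a different construction, in which heavy cliques force each color to behave like a set $\Gamma_M$.

\begin{proposition}\label{prop:lower}
For all $k\ge2$ and $0<\eps<1/(2k)$, we have $S_k(\eps)=\Omega(\Lambda^2/\eps)$.
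\end{proposition}

\begin{proof}
We apply Lemma~\ref{lem:weighted} in four cases. In the last three, $\eps<1/(4k)$ and $\Lambda=\Theta(\log k)$. Let $k_0$ be a sufficiently large absolute constant.

\medskip\noindent\textbf{Case 1: $\eps\ge1/(4k)$.}
Choose a prime $p\in[2/\eta,4/\eta]$, and choose $r$ with $pk<p^r\le p^2k$. Then $r>1+\log k/\log p\ge\Lambda/2$. If $r<r_0$, the trivial bound $S_k(\eps)>k$ suffices. Otherwise, every coloring of $Y(p,r)$ costs more than $(1-2/p)/(2k)\ge\eps$ by Lemma~\ref{lem:far}. Lemma~\ref{lem:cover} gives $S_k(\eps)>\lfloor2^{-13}r^2k\rfloor=\Omega(\Lambda^2/\eps)$.

\medskip\noindent\textbf{Case 2: $k\ge k_0$ and $k^{-3}\le\eps<1/(4k)$.}
Choose $r$ with $5k<5^r\le25k$. Take $D:=\lfloor1/(4k\eps)\rfloor\le k^2$ disjoint copies of $Y(5,r)$, with uniform weights. By Lemma~\ref{lem:far}, every coloring costs at least $8/(25kD)>\eps$.

Let $m:=\lfloor2^{-13}r^2k\rfloor$, and sample $\lfloor Dm/2\rfloor=\Omega(\log^2k/\eps)$ vertices. A given copy receives more than $m$ of them with probability at most $e^{-m/6}$. By Lemma~\ref{lem:cover}, the sample fails to be $k$-colorable with probability at most $k^2(e^{-m/6}+k^{-10})<1/2$.

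\medskip\noindent\textbf{Case 3: $k\ge k_0$ and $\eps<k^{-3}$.}
Choose $Q=2^r$ with $Q^4\le k<16Q^4$, and let $Y=Y(2,r)$. Put $D:=\lfloor k/(2Q)\rfloor$ and $\rho:=64k\eps\le1/2$. Fix disjoint sets $L_1,\dots,L_D\subseteq[k]$ of size $Q/2$. The weighted graph has the following parts.
\begin{enumerate}
\item A clique $P$ on the vertex set $[k]$. Each vertex has weight $1/(4k)$.
\item For each nonzero $y\in\F_2^r$, a clique $K_y$ on $k$ vertices, each of weight $1/(4k(Q-1))$. Its vertices carry labels from $\F_2^r$, and each label is used at least $\lfloor k/Q\rfloor\ge k/(2Q)$ times.
\item An independent set $A=[D]\times V(Y)$, with total weight $\rho$ spread uniformly. The vertex $(i,x,v)$ is joined to each $c\in P\setminus L_i$. It is also joined to a vertex of $K_y$ with label $u$ whenever $x\cdot u\ne y\cdot v$.
\item An isolated vertex carrying the remaining weight.
\end{enumerate}

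\emph{Every coloring costs more than $\eps$.} A monochromatic edge inside one of the cliques costs at least $(4kQ)^{-2}\ge k^{-5/2}/16>\eps$. So suppose that each clique contains every color exactly once. After renaming the colors, each $c\in P$ has color $c$. Let $u_c(y)$ be the label of the vertex of color $c$ in $K_y$.

Call $(x,v)$ \emph{cheap for $c$} if $x\cdot u_c(y)\ne y\cdot v$ for at most a quarter of the nonzero $y$. For $v\ne v'$, we have $y\cdot v\ne y\cdot v'$ for more than half of the nonzero $y$. Hence, for each $c$ and $x$, at most one $v$ gives a cheap pair. As $|L_i|=Q/2$, at least half of the vertices $(i,x,v)$ are cheap for no color in $L_i$.

Whatever color such a vertex receives, its neighbors of that color weigh at least $1/(16k)$. They lie in $P$ if the color is outside $L_i$, and in the cliques $K_y$ otherwise. The total cost is therefore at least $\rho/(32k)=2\eps$.

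\emph{The sample is usually colorable.} Let $m:=\lfloor2^{-14}r^2Q\rfloor$, and sample $\lfloor Dm/(2\rho)\rfloor=\Omega(\log^2k/\eps)$ vertices. For each $i$, generate in advance an independent list of $m$ uniform vertices of $Y$, and use it to supply the first $m$ samples that fall in $\{i\}\times V(Y)$. The probability that some list is too short is at most $De^{-m/6}$. By Lemma~\ref{lem:cover} with $Q/2$ in place of $k$, except with probability $D(Q/2)^{-10}$, each list $i$ is covered by sets $\Gamma_{M_c}$ with $c\in L_i$.

We can arrange that each $M_c$ is a uniform symmetric matrix, and that the tuples $(M_c)_{c\in L_i}$ are independent for different $i$. To do so, choose independent uniform symmetric matrices $R_i$, and apply $(x,v)\mapsto(x,v-R_ix)$ to list $i$. The new list is uniform and independent of $R_i$. Cover it by a fixed rule, taking zero matrices if no cover exists, and add $R_i$ to each matrix.

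Fix $y\ne0$ and $u$. The number of $c\in\bigcup_iL_i$ with $M_cy=u$ is a sum of $D$ independent variables in $[0,Q/2]$, and its mean is $D/2\le k/(4Q)$. By Hoeffding's inequality, it exceeds $k/(2Q)$ with probability at most $e^{-k/Q^3}\le e^{-Q}$. The total failure probability is thus at most
\[
 De^{-m/6}+D(Q/2)^{-10}+Q^2e^{-Q}<1/2,
\]
since $D\le8Q^3$ and $Q$ is large.

Suppose that no failure occurs. Give each $c\in P$ color $c$. In each $K_y$, assign the colors $c\in\bigcup_iL_i$ to distinct vertices, with color $c$ going to a vertex labeled $M_cy$. Assign the remaining colors bijectively to the remaining vertices. Give each sampled vertex $(i,x,v)$ a color $c\in L_i$ with $v=M_cx$. This vertex is not adjacent to $c\in P$. It is not adjacent to the vertex of color $c$ in any $K_y$ either, because $x\cdot M_cy=y\cdot v$. So the coloring is proper on the sample.

\medskip\noindent\textbf{Case 4: $k<k_0$ and $\eps<1/(4k)$.}
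We only need $S_k(\eps)=\Omega(1/\eps)$, which is trivial if $\eps>1/(8k^2)$. Otherwise, take a clique with $k$ vertices of weight $1/(2k)$ and one vertex of weight $4k\eps$, and put the remaining weight on an isolated vertex. Every coloring costs at least $2\eps$. A sample of size $\lfloor1/(8k\eps)\rfloor$ misses the vertex of weight $4k\eps$ with probability at least $1/2$, and it is then $k$-colorable.
\end{proof}

Theorem~\ref{thm:csp} and Propositions~\ref{prop:dense} and~\ref{prop:lower} together prove Theorem~\ref{thm:main}.

\section{Concluding remarks}

The two factors of $\log k$ have separate origins in Lemma~\ref{lem:general}. One is the number of colored vertices that must be inspected to estimate all $k$ options for a new vertex. The other is the information carried by each inspected color. The symplectic construction has the same two factors: an $r\times r$ matrix is specified by $r$ vectors with $r$ coordinates each, and $r=\Theta(\log k)$.

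Two questions remain. First, for binary constraints Theorem~\ref{thm:csp} is optimal in $k$ and $\eps$, but we have not optimized the factor $\ell^7$. It has been asked whether a nearly linear dependence on $\ell$ is compatible with a polylogarithmic dependence on $k$ (see~\cite{BS2,BCCFM}), and we do not settle this. Second, our lower bound concerns the number of vertices in a random induced subgraph. It does not determine how many edge queries an adaptive tester needs.

\end{document}
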